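# Kesten's ratio conjecture for the return times of recurrent random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_n^{(r)}$ be the probability that a random walk makes its $r$-th return to the origin at time $n$. Kesten conjectured in 1963 that $f_n^{(r)}/f_n^{(1)}\to r$ for recurrent lattice walks, and proved this in 1970 for symmetric walks. We prove the conjecture with no symmetry, moment or tail assumption. The result holds on every countable group that is not locally finite, and it fails for some recurrent walk on every countably infinite locally finite group. We also show that the first-return probability $f_n^{(1)}$ gives the exact time dependence of the lattice walk killed on a finite set.

## 1. Introduction

Let $G$ be a countable group with identity $e$. Let $S_n=S_0\xi_1\cdots\xi_n$ be an irreducible random walk whose steps $\xi_i$ are independent with law $p$. Put
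$$u_n=\mathbb P_e(S_n=e),\qquad T_D=\inf\{n\ge1:S_n\in D\},\qquad f_n=\mathbb P_e(T_{\{e\}}=n).$$
Let $f^{(r)}$ be the $r$-fold convolution of $f$, so that $f^{(r)}_n$ is the probability that the $r$-th return occurs at time $n$. The period is $\nu=\gcd\{n\geq1:u_n>0\}$. Throughout, $n\to\infty$ through multiples of $\nu$.

### Previous results

Kesten and Spitzer [KS] proved ratio limit theorems for the tails of return times of general walks on $\mathbb Z^d$. Kesten [K1] then studied the individual terms, and left open the conjecture that for recurrent walks
$$\lim_{n\to\infty} f_n^{(r)}/f_n=r,\qquad r=2,3,\dots\tag{K}$$
For this history we follow Grimmett [G, §3.3]. To our knowledge, (K) was known in two situations.

* **Symmetric walks.** Kesten [K3] proved (K) for aperiodic recurrent symmetric lattice walks.
* **Walks for which $f_n$ is known to be regularly varying.** Here (K) follows by dominated convergence. Such asymptotics are due to Kesten [K1] on $\mathbb Z$, for finite variance or normal attraction to a symmetric stable law; to Jain and Pruitt [JP] on $\mathbb Z^2$, for finite variance; and to Uchiyama [U1, U2] on $\mathbb Z$, for attraction to a strictly stable law of index in $(1,2)$.

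These results do not cover, for example, a general mean-zero walk on $\mathbb Z$.

### New results

A group is *locally finite* if all its finitely generated subgroups are finite. No infinite finitely generated group is locally finite.

**Theorem 1.** *Consider an irreducible recurrent random walk on a countable group that is not locally finite.*

*(a) There is a constant $C$, depending only on $p$, such that for every $m\ge1$,*
$$\limsup_{n\to\infty}\frac1{f_n}\sum_{k=m}^{n-m}f_kf_{n-k}\le\frac{C}{u_0+\dots+u_{m-1}}.$$

*(b) For every $r\geq1$, $f_n^{(r)}/f_n\to r$. In particular, Kesten's conjecture is true.*

*(c) If $\nu=1$, then $\sum_{x\in D}\mathbb P_x(T_D=n)\sim f_n$ for every finite nonempty set $D$.*

For nonempty $D$ and $n\geq 1$, define
$$q_n^D(x,y)=\mathbb P_x(S_n=y,\ T_D\ge n),\qquad q_0^D=0,\qquad \Gamma_D(x,y)=\sum_{n\ge1}q_n^D(x,y).$$

**Theorem 2.** *Consider an irreducible recurrent walk with $\nu=1$, either on $\mathbb Z^2$, or on $\mathbb Z$ with infinite variance. For finite nonempty $D$, the limits*
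$$h_D(x)=\lim_{|y|\to\infty}\Gamma_D(x,y),\qquad \hat h_D(y)=\lim_{|x|\to\infty}\Gamma_D(x,y)$$
*exist, and for all $x,y$,*
$$q_n^D(x,y)/f_n\to h_D(x)\hat h_D(y),\qquad \mathbb P_x(T_D=n)/f_n\to h_D(x).$$

The functions $h_D,\hat h_D$ are classical [S]. A theorem of Kesten, as quoted in [U1, §2.4], gives the same limit with the set-dependent denominator $\sum_{x\in D}\mathbb P_x(T_D=n)$. What is new in Theorem 2 is that the single denominator $f_n$ works for every $D$ and every such walk. Our proof does not use Kesten's theorem.

The assumption on the group in Theorem 1 is sharp.

**Theorem 3.** *Every countably infinite locally finite group carries a symmetric, fully supported, recurrent random walk with $\limsup_n f_n^{(2)}/f_n=\infty$.*

Recurrence cannot be dropped either. For the transient walks treated in [DK], $f_n$ is regularly varying, so the limit in (K) is $r(\sum_nf_n)^{r-1}$.

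### Method

The proof of Theorem 2 uses an identity from Uchiyama's treatment of the killed walk [U1]. He writes its generating function as $\pi_{y-x}-\pi_{-x}\pi_y/\pi_0$, where $\pi_x$ is the generating function of the free walk. He then linearises the product about the boundary values given by the potential kernel. For fixed $x,y$ the cross terms are negligible, and everything is expressed through $f_n$. He justifies this by Fourier estimates, which require attraction to a stable law.

We show that a similar linearisation is valid for every recurrent walk in Theorem 1 (Proposition 8). Conjecture (K) is its simplest instance, and Theorem 2 comes from applying it to Uchiyama's identity.

The main ingredient of Theorem 1 is a surgery that merges two long excursions into one (Section 3). An arbitrary short loop can be inserted during the surgery and recovered afterwards. By recurrence the total weight of short loops is large, so the weight of pairs of long excursions must be small.

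## 2. Words, and regularity in time

In Sections 2–4 the hypotheses of Theorem 1 are in force.

A *word* is a finite sequence $w=(w_1,\dots,w_n)$ of elements of the support of $p$. Its *length* is $|w|=n$ and its *weight* is $p(w)=\prod_i p(w_i)$. Its *positions* are $w(t)=w_1\cdots w_t$ for $0\le t\le n$. Its *range* $R(w)$ is the set of its positions, and $\rho(w)=|R(w)|$. Juxtaposition of words denotes concatenation.

A *loop* is a word, possibly empty, that ends at $e$. An *excursion* is a nonempty loop with $w(t)\ne e$ for $0<t<|w|$. The loops of length $n$ have total weight $u_n$, and the excursions of length $n$ have total weight $f_n$. By irreducibility, every finite subset of $G$ lies in the range of some loop.

Fix nonempty loops $\alpha,\beta$ with $|\beta|=|\alpha|+\nu$.

**Lemma 4.** $f_n^{1/n}\to1$. *In particular, $f_n>0$ for all large multiples $n$ of $\nu$.*

*Proof.* Let $\varepsilon>0$. Since $\sum u_l=\infty$, there are $l\ge1$ and a finite set $\mathcal V$ of loops of length $l$ with total weight at least $e^{-\varepsilon l}$. Let $K$ be the union of the ranges of $\alpha$, $\beta$ and the members of $\mathcal V$. Since $G$ is infinite, we can choose $x$ with $e\notin xK$. Choose an excursion $E_1E_2$ such that $E_1$ ends at $x$.

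Every large multiple $n$ of $\nu$ can be written as $|E_1E_2|+i|\alpha|+j|\beta|+kl$, with $i,j,k\geq0$ and $i,j$ bounded. The words
$$E_1\alpha^i\beta^jV_1\cdots V_kE_2,\qquad V_1,\dots,V_k\in\mathcal V,$$
are distinct excursions of length $n$. Hence $f_n\ge c\,e^{-\varepsilon n}$, with $c>0$ independent of $n$. ∎

Ratio statements of the next kind go back to [KS, K1]. We give a proof in our setting by Kesten's pattern-exchange method [K2].

**Lemma 5.** *Fix $D,x,y$ and $\varepsilon>0$. There is $c>0$ such that, for all large $n$,*
$$|q_{n+\nu}^D(x,y)-q_n^D(x,y)|\le\varepsilon\, q_n^D(x,y)+e^{-cn}.$$

*Proof.* Choose a loop $\gamma$ whose range strictly contains $R(\alpha)\cup R(\beta)$. The loops $P=\alpha\gamma$ and $Q=\beta\gamma$ have the same range, and $|Q|=|P|+\nu$.

The word $P$ is not a prefix of $Q$. Otherwise $\beta=\alpha V$ for a nonempty loop $V$, and $\gamma$ is a prefix of $V\gamma$. Then $\gamma$ is a prefix of a power of $V$, so $R(\gamma)\subset R(V)\subset R(\beta)$, a contradiction.

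Let $\mathcal C$ consist of $P$ and all words of length $|Q|$ that do not begin with $P$. It contains $Q$, its total weight is $1$, and no member is a prefix of another. Every word factors uniquely into *blocks* from $\mathcal C$, followed by a remainder that has no prefix in $\mathcal C$. Let $I(w)$ and $J(w)$ be the numbers of blocks of $w$ equal to $P$ and to $Q$, and put
$$\theta(w)=\frac{p(Q)\,I(w)}{p(P)\,(J(w)+1)}.$$

The blocks of $\xi_1,\xi_2,\dots$ are independent, and each equals $w\in\mathcal C$ with probability $p(w)$. A word of length $n$ has between $\lfloor n/|Q|\rfloor$ and $n$ blocks. By Hoeffding's inequality and a union bound over the number of blocks, the words of length $n$ with $J=0$ or $|\theta-1|>\varepsilon$ have exponentially small total weight.

Let $\Omega_n$ be the set of words counted by $q_n^D(x,y)$, and let $n>|Q|$. A block $P$ or $Q$ is a loop and is not the whole word. So every site it visits is visited at an *interior* time, meaning a time other than the first and last of the whole word. Exchanging $P$ and $Q$ therefore preserves both the endpoint and the set of sites visited at interior times.

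The exchange is thus a bijection between words of $\Omega_n$ with a marked $P$-block and words of $\Omega_{n+\nu}$ with a marked $Q$-block. Consequently
$$\sum_{w'\in\Omega_{n+\nu},\ J(w')\ge1}p(w')=\sum_{w\in\Omega_n}p(w)\theta(w).$$
Since $\theta=O(n)$ on $\Omega_n$, the lemma follows. ∎

For fixed $m\geq1$, write
$$M_n=\sum_{k=m}^{n-m}f_kf_{n-k}.$$

**Corollary 6.** $f_{n+\nu}/f_n\to1$ *and* $M_{n+\nu}/M_n\to1$.

*Proof.* The first claim follows from Lemmas 4 and 5. For the second, put $\phi_i=f_{i\nu}$, $\mu=\lceil m/\nu\rceil$ and $s=\lfloor j/2\rfloor$. By the first claim, as $j\to\infty$,
$$M_{(j+1)\nu}=\sum_{i=\mu}^{s}\phi_i\phi_{j-i+1}+\sum_{i=s}^{j-\mu}\phi_{i+1}\phi_{j-i}=(1+o(1))\,(M_{j\nu}+\phi_s\phi_{j-s}).$$
For each fixed $t$, the term $\phi_{s+t}\phi_{j-s-t}$ of $M_{j\nu}$ is asymptotic to $\phi_s\phi_{j-s}$. Hence $\phi_s\phi_{j-s}=o(M_{j\nu})$. ∎

## 3. Merging two excursions: proof of Theorem 1(a)

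The following lemma provides many ways to attach one excursion to another without creating a visit to $e$. Its proof uses the symmetry sets of additive combinatorics (see [TV]) and the standard packing of balls along a geodesic.

**Lemma 7.** *Let $F\subset G$ be a finite set that contains $e$ and generates an infinite subgroup. Let $X,Y\subset G$ be finite, with $|X|\ge|Y|\ge1$. Then at least $|X||Y|/40$ triples $(a,z,b)\in X\times F\times Y$ satisfy $e\notin azb^{-1}Y$.*

*Proof.* Put $\partial(g)=|Y\setminus Yg|=\frac12|Y\triangle Yg|$. Then $\partial(g^{-1})=\partial(g)$ and $\partial(gg')\le\partial(g)+\partial(g')$. The condition on the triple says that $b\notin Yaz$. For given $a,z$, it therefore holds for exactly $\partial(az)$ values of $b$. Let
$$H=\{g:\partial(g)\le|Y|/20\}.$$
It suffices to show that $aF\not\subset H$ for at least half of the elements $a\in X$.

The set $H$ is symmetric and contains $e$. Every $g$ in the product set $H^{10}$ satisfies $|Y\cap Yg|\ge|Y|/2$. Since $\sum_g|Y\cap Yg|=|Y|^2$, we obtain $|H^{10}|\le2|Y|$.

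If $H$ generates a finite group, then $aF\subset H$ is impossible for every $a$. Indeed, it would give $a\in H$ and hence $F\subset H^2$.

If $H$ generates an infinite group, choose elements $g_0,g_3,g_6,g_9$ of word lengths $0,3,6,9$ with respect to the finite set $H$. The four sets $g_iH$ are disjoint and lie in $H^{10}$. Thus $|H|\le|Y|/2\le|X|/2$, and at least half of the elements of $X$ lie outside $H$. ∎

Since $G$ is not locally finite, we can fix a loop $Z$ whose range $F=R(Z)$ generates an infinite subgroup. For each $z\in F$, fix a splitting $Z=Z'_zZ''_z$ in which $Z'_z$ ends at $z$.

Now fix $m\geq1$ and a finite nonempty set $\mathcal W$ of loops of length less than $m$. Put
$$K=\bigcup_{W\in\mathcal W}R(W),\qquad N=160\,|F|\,(|F|+2|K|).$$
Note that $e\in K$.

The number $M_n$ is the total weight of pairs $(A,B)$ of excursions with $|A|+|B|=n$ and $|A|,|B|\ge m$. We distinguish three types of pair:

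* Type 0: $\rho(A)<N$ and $\rho(B)<N$.
* Type I: $\rho(A)\ge N$ and $\rho(B)\le\rho(A)/2$.
* Type II: $\rho(A)\ge N$ and $\rho(A)/2<\rho(B)\le\rho(A)$.

Denote their total weights by $M^0_n$, $M_n^{\rm I}$ and $M_n^{\rm II}$. By the symmetry between $A$ and $B$,
$$M_n\le M_n^0+2M_n^{\rm I}+2M_n^{\rm II}.\tag{1}$$

### Type 0

Fix a word $V$ with $\rho(V)\ge2N$. For a pair of type 0, the word $AB$ determines the pair and does not contain $V$ as a consecutive subword. By Lemma 4,
$$M_n^0\le(1-p(V))^{\lfloor n/|V|\rfloor}=o(f_n).\tag{2}$$

### Type I

Let $(A,B)$ be of type I and let $W\in\mathcal W$. Call $a\in R(A)$ *admissible* if $e\notin a(K\cup R(B))$. The number of admissible sites is at least
$$\rho(A)-|K|-\rho(B)\ge\rho(A)/4.$$
For admissible $a$, split $A=A_1A_2$ at its first visit to $a$, and set
$$L=A_1\,W\,B\,A_2.$$
The inserted part $WB$ stays in $a(K\cup R(B))$, so $L$ is an excursion. Also $p(L)=p(A)p(B)p(W)$ and $\rho(L)\le2\rho(A)$.

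*The pair $(L,a)$ determines $(A,B,W)$.* The word $A_1$ ends at the first visit of $L$ to $a$. The subsequent visits to $a$ cut off successive loops. Since $|W|<m\leq|B|$ and $B$ is an excursion, $B$ is the first of these loops that has length at least $m$. This also identifies $W$ and $A_2$.

Sum over all $(A,B,W,a)$ with $|L|=n$, giving each the weight $4p(L)/\rho(A)\le8p(L)/\rho(L)$. We obtain
$$\sum_{W\in\mathcal W}p(W)M^{\rm I}_{n-|W|}\le\sum_{L}\ \sum_{a\in R(L)}\frac{8p(L)}{\rho(L)}=8f_n,\tag{3}$$
where $L$ runs over all excursions of length $n$.

### Type II

Let $(A,B)$ be of type II and let $W\in\mathcal W$. For $(a,z,b)\in R(A)\times F\times R(B)$, put $c=azb^{-1}$. Call the triple *admissible* if
$$e\notin cR(B),\qquad e\notin aF,\qquad e\notin cK,\qquad b\notin K.$$
By Lemma 7, the first condition holds for at least $\rho(A)^2/80$ triples. The second fails for at most $|F|^2\rho(A)$ triples. Each of the last two fails for at most $|F||K|\rho(A)$ triples. By the choice of $N$, at least $\rho(A)^2/160$ triples are admissible.

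For an admissible triple, split $A=A_1A_2$ at its first visit to $a$, and split $B=B_1B_2$ at its first visit to $b$. Set
$$L=A_1\,Z'_z\,B_2\,W\,B_1\,Z''_z\,A_2.$$
The positions of $L$ at the ends of the seven pieces are
$$a,\quad az,\quad c,\quad c,\quad cb=az,\quad a,\quad e.$$
The pieces $Z_z'$ and $Z_z''$ stay in $aF$, the pieces $B_2$ and $B_1$ stay in $cR(B)$, and $W$ stays in $cK$. None of these sets contains $e$, so $L$ is an excursion. Moreover $a,c\in R(L)$, and
$$p(L)=p(Z)p(A)p(B)p(W),\qquad \rho(L)\le\rho(A)+\rho(B)+|F|+|K|\le3\rho(A).$$

*The quadruple $(L,a,z,c)$ determines $(A,B,W,b)$.* We have $b=c^{-1}az$, and $b\neq e$ because $b\notin K$. The pieces of $L$ are recovered from left to right as follows.

1. The word $A_1$ ends at the first visit to $a$. It is followed by the known word $Z'_z$.
2. The word $B_2$ ends at the next visit to $c$, because $B$ is an excursion and $b\ne e$.
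3. The word $WB_1$ ends at the next visit to $cb$. Indeed, $b\notin K$, and $B_1$ reaches $b$ only at its end.
4. Within $WB_1$, the word $W$ ends at the last visit to $c$, because $B_1$ does not return to its starting point.
5. After the known word $Z_z''$, the remainder is $A_2$.

For a given $L$ there are at most $|F|\rho(L)^2$ triples $(a,z,c)$. Sum over all admissible data with $|L|=n+|Z|$, giving each the weight $160p(L)/\rho(A)^2\le1440p(L)/\rho(L)^2$. We obtain
$$p(Z)\sum_{W\in\mathcal W}p(W)M^{\rm II}_{n-|W|}\le1440\,|F|\,f_{n+|Z|}.\tag{4}$$

### Conclusion

The lengths $|W|$ and $|Z|$ are multiples of $\nu$. By Corollary 6, $M_{n-|W|}\sim M_n$ and $f_{n+|Z|}\sim f_n$. Combining (1)–(4) gives
$$\Big(\sum_{W\in\mathcal W}p(W)\Big)\limsup_{n\to\infty}\frac{M_n}{f_n}\le C:=16+\frac{2880\,|F|}{p(Z)}.$$
The constant $C$ depends on neither $m$ nor $\mathcal W$. Let $\mathcal W$ increase to the set of all loops of length less than $m$, whose total weight is $u_0+\dots+u_{m-1}$. This proves Theorem 1(a). ∎

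## 4. Linearisation: proof of Theorem 1(b) and (c)

Let $\mathcal R$ be the space of real sequences $(b_n)_{n\ge0}$ that vanish off the multiples of $\nu$ and satisfy
$$b_n=O(f_n),\qquad b_{n+\nu}-b_n=o(f_n)\qquad(n\to\infty).$$
Such sequences are absolutely summable, and we write $\Sigma b=\sum_n b_n$. Given Theorem 1(a), the next step is a standard argument from the theory of subexponential sequences [CNW].

**Proposition 8.** *If $b,c\in\mathcal R$, then*
$$(b*c)_n=(\Sigma b)\,c_n+(\Sigma c)\,b_n+o(f_n).$$
*In particular, $b*c\in\mathcal R$.*

*Proof.* Choose $C_1$ such that $|b_k|,|c_k|\le C_1f_k$ for all large $k$. For large $m$ and $n>2m$,
$$\Big|(b*c)_n-\sum_{k<m}b_kc_{n-k}-\sum_{k<m}c_kb_{n-k}\Big|\le C_1^2\sum_{k=m}^{n-m}f_kf_{n-k}.$$
For each fixed multiple $k$ of $\nu$, we have $c_{n-k}=c_n+o(f_n)$, and likewise for $b$. By Theorem 1(a),
$$\limsup_n\frac{|(b*c)_n-(\Sigma b)c_n-(\Sigma c)b_n|}{f_n}\le C_1\sum_{k\ge m}(|b_k|+|c_k|)+\frac{C_1^2C}{u_0+\dots+u_{m-1}}.$$
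By recurrence, the right side tends to $0$ as $m\to\infty$. ∎

**Proof of Theorem 1(b).** We have $f\in\mathcal R$ by Corollary 6, and $\Sigma f^{(r)}=1$ by recurrence. By induction, $f^{(r)}\in\mathcal R$ and
$$f_n^{(r+1)}=f_n^{(r)}+f_n+o(f_n)=(r+1)f_n+o(f_n).\qquad∎$$

**Proof of Theorem 1(c).** Let $\nu=1$. We first check that $q^D(x,y)\in\mathcal R$ for every nonempty $D$ and all $x,y$. By left translation we may assume that $e\in D$. To a path counted by $q_n^D(x,y)$, prepend a fixed shortest path from $e$ to $x$ and append a fixed shortest path from $y$ to $e$. The result is an excursion. Hence $q_n^D(x,y)=O(f_{n+k})=O(f_n)$ for some fixed $k$. The second condition defining $\mathcal R$ follows from Lemmas 4 and 5.

Let $z\notin D$ and $D'=D\cup\{z\}$. Decomposing a path at its first interior visit to $z$ gives
$$q^D(x,y)=q^{D'}(x,y)+q^{D'}(x,z)*q^D(z,y).\tag{5}$$
By Proposition 8,
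$$q_n^D(x,y)=q_n^{D'}(x,y)+\Gamma_{D'}(x,z)\,q_n^D(z,y)+q_n^{D'}(x,z)\,\Gamma_D(z,y)+o(f_n).\tag{6}$$
Recurrence gives $\sum_{y\in D}\Gamma_D(z,y)=1$. Recurrence of the reversed walk gives $\sum_{x\in D'}\Gamma_{D'}(x,z)=1$. Sum (6) over $x\in D'$ and $y\in D$, and cancel $\sum_{y\in D}q_n^D(z,y)$ from both sides. This yields
$$\sum_{x,y\in D}q_n^D(x,y)=\sum_{x,y\in D'}q_n^{D'}(x,y)+o(f_n).$$
The left side is $\sum_{x\in D}\mathbb P_x(T_D=n)$, and it equals $f_n$ when $|D|=1$. Induction on $|D|$ completes the proof. ∎

## 5. The killed walk: proof of Theorem 2

We now use additive notation and write $q_n=q_n^{\{0\}}$. Define
$$\mathsf a(x)=\sum_{n\ge0}\big[u_n-\mathbb P_x(S_n=0)\big],\qquad \mathsf a^\dagger(x)=\mathsf a(x)+\mathbf 1_{\{x=0\}},$$
$$g_n(x,y)=\mathbb P_x(S_n=y;\ S_0,\dots,S_n\ne0),\qquad g(x,y)=\sum_{n\ge0}g_n(x,y).$$
We use three classical facts, valid under the hypotheses of Theorem 2 [S, §§11–13 and 28–29].

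* **(P1)** $0\le\mathsf a<\infty$, and $\sum_zp(z-x)\mathsf a(z)=\mathsf a^\dagger(x)$.
* **(P2)** $g(x,y)=\mathsf a(x)+\mathsf a(-y)-\mathsf a(x-y)$.
* **(P3)** For each $x$, $\mathsf a(x+y)-\mathsf a(y)\to0$ as $|y|\to\infty$.

**Step 1: hitting the origin.** Let $\eta_n(x)$ be the probability that the walk started at $x$ first visits $0$ at time $n\ge0$. Thus $\eta(x)=q(x,0)$ for $x\ne0$, and $\eta_n(0)=\mathbf 1_{\{n=0\}}$.

For $0<s<1$, put $\pi_x=\sum_n\mathbb P_0(S_n=x)s^n$. By first-passage decompositions, the generating functions of $f$, $\eta(x)$ and $(g_n(x,y))_n$ are, respectively,
$$1-1/\pi_0,\qquad \pi_{-x}/\pi_0,\qquad \pi_{y-x}-\pi_{-x}\pi_y/\pi_0.$$
The last expression is the one used in [U1, §4]. Dividing it by $\pi_0$ and comparing coefficients gives
$$g_n(x,y)-\sum_{k=0}^nf_k\,g_{n-k}(x,y)=\eta_n(x-y)-\big(\eta(x)*\eta(-y)\big)_n.$$
All the sequences involved belong to $\mathcal R$. Proposition 8 and (P2) therefore give
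$$\frac{\eta_n(x)+\eta_n(-y)-\eta_n(x-y)}{f_n}\to\mathsf a(x)+\mathsf a(-y)-\mathsf a(x-y).$$

The ratio $\eta_n(x)/f_n$ is bounded for each $x$. By the last display, every pointwise subsequential limit has the form $\mathsf a+\lambda$, where $\lambda$ is additive. Such a limit is nonnegative, so (P3) gives $k\lambda(x)\ge-\mathsf a(kx)=o(k)$ as $k\to\infty$. Hence $\lambda\geq0$ everywhere, which forces $\lambda=0$.

Reversing the order of the steps shows that $q_n(0,y)=q_n(-y,0)$. We conclude that
$$q_n(x,0)/f_n\to\mathsf a^\dagger(x),\qquad q_n(0,y)/f_n\to\mathsf a^\dagger(-y).\tag{7}$$

**Step 2: killing at one point.** Fix $y$, and let $\varphi$ be a pointwise subsequential limit of $q_n(\cdot,y)/f_n$. By (7), $\varphi(0)=\mathsf a^\dagger(-y)$. For $n\geq1$,
$$q_{n+1}(x,y)=\sum_{z\ne0}p(z-x)q_n(z,y).$$
Appending a shortest path from $y$ to $0$ shows that $q_n(z,y)\le C_y\,q_{n+k}(z,0)$, with $C_y$ and $k$ independent of $z$ and $n$. By (7) and (P1),
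$$\sum_{z\ne0}p(z-x)\frac{q_{n+k}(z,0)}{f_n}=\frac{q_{n+k+1}(x,0)}{f_n}\to\mathsf a^\dagger(x)=\sum_{z\ne0}p(z-x)\mathsf a(z).$$
Thus the dominating terms converge pointwise, and their sums converge to the sum of the limits. The generalised dominated convergence theorem gives
$$\varphi(x)=\sum_{z\ne0}p(z-x)\varphi(z)\qquad\text{for all }x.\tag{8}$$

To identify $\varphi$, let $\Pi$ be the transition kernel restricted to the nonzero sites. On those sites put $\varphi_t=\min(\varphi,t)$ and $\mu_t=\varphi_t-\Pi\varphi_t$. By (8), $\mu_t\ge0$, and $\mu_t\to0$ pointwise as $t\to\infty$. By recurrence, $\Pi^j\varphi_t\to0$ as $j\to\infty$, so
$$\varphi_t(x)=\sum_{w\ne0}g(x,w)\mu_t(w).$$
By (P1) and (P2), $\sum_zp(z)g(z,w)=1$ for $w\ne0$. Hence
$$\sum_{w\neq0}\mu_t(w)=\sum_{z\ne0}p(z)\varphi_t(z)\to\varphi(0).$$
By (P2) and (P3), $g(x,w)\to\mathsf a(x)$ as $|w|\to\infty$. Letting $t\to\infty$ therefore gives $\varphi(x)=\mathsf a(x)\varphi(0)$ for $x\ne0$. This identifies every subsequential limit, and so
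$$q_n(x,y)/f_n\to\mathsf a^\dagger(x)\,\mathsf a^\dagger(-y).$$
By (P2), (P3) and $\Gamma_{\{0\}}(x,0)=\Gamma_{\{0\}}(0,y)=1$, the two factors are $h_{\{0\}}(x)$ and $\hat h_{\{0\}}(y)$. Translation gives the result for every singleton.

**Step 3: adding a point.** Assume the result for $D$, and let $D'=D\cup\{z\}$ with $z\notin D$. Summing (5) over time gives
$$\Gamma_{D'}(x,y)=\Gamma_D(x,y)-\Gamma_{D'}(x,z)\Gamma_D(z,y),\qquad \Gamma_{D'}(x,z)=\frac{\Gamma_D(x,z)}{1+\Gamma_D(z,z)}.$$
Hence $h_{D'}$ and $\hat h_{D'}$ exist, and they satisfy
$$h_{D'}(x)=h_D(x)-\Gamma_{D'}(x,z)h_D(z),\qquad \hat h_D(y)=\hat h_{D'}(y)+\hat h_{D'}(z)\Gamma_D(z,y).$$
Substituting the induction hypothesis into (6) now yields
$$\frac{q_n^{D'}(x,y)+q_n^{D'}(x,z)\Gamma_D(z,y)}{f_n}\to h_{D'}(x)\big[\hat h_{D'}(y)+\hat h_{D'}(z)\Gamma_D(z,y)\big].$$
Taking $y=z$ gives $q_n^{D'}(x,z)/f_n\to h_{D'}(x)\hat h_{D'}(z)$. Subtracting then gives the required limit for every $y$.

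Finally, $\sum_{y\in D}\Gamma_D(x,y)=1$ for all $x$, so $\sum_{y\in D}\hat h_D(y)=1$. Summing over $y\in D$ gives $\mathbb P_x(T_D=n)/f_n\to h_D(x)$. ∎

## 6. Locally finite groups: proof of Theorem 3

Write $G$ as an increasing union of nontrivial finite subgroups $G_1\subset G_2\subset\cdots$, and let $\lambda_k$ be the uniform law on $G_k$. We define
$$p_1=\lambda_1,\qquad p_{k+1}=(1-\varepsilon_k)p_k+\varepsilon_k\lambda_{k+1},$$
choosing $\varepsilon_k\in(0,1)$ inductively. Each $p_k$ is symmetric, with support exactly $G_k$.

For the walk with step law $p_k$, the transition matrix restricted to $G_k\setminus\{e\}$ is strictly positive. By the Perron–Frobenius theorem, $f_n\sim c\kappa^n$ for some $c,\kappa>0$. Hence $f_n^{(2)}/f_n\to\infty$. This walk is also recurrent, so there is $n_k\ge k$ with
$$f_{n_k}^{(2)}>k\,f_{n_k},\qquad\sum_{n\le n_k}u_n>k.\tag{9}$$
These strict inequalities involve only finitely many steps. They therefore hold for every step law within some $\ell^1$-distance $\delta_k>0$ of $p_k$. Set
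$$\varepsilon_k=2^{-k-1}\min(1,\delta_1,\dots,\delta_k).$$

Then $p_k$ converges in $\ell^1$ to a symmetric probability $p$, and $\|p-p_k\|_1\le\delta_k$ for every $k$. Since $p\ge p_k\prod_{j\ge k}(1-\varepsilon_j)$, the law $p$ has full support. Its walk satisfies (9) for every $k$. It is therefore recurrent, and $\limsup_n f_n^{(2)}/f_n=\infty$. ∎
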